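\documentclass[final]{siamltex}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newtheorem{rem}{Remark}

\title{Universality of Demmel and Related Condition Numbers for Entries of Finite Variance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be a real or complex $m\times n$ matrix ($m\ge n$) with independent, identically distributed entries, and let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $A^*A$. We study the ratios $\kappa_k^2=\sum_j\lambda_j/\lambda_k$, the first of which is the squared Demmel condition number. Dharmawansa, McKay and Chen found their limit laws for $k=1,2$, complex Gaussian entries and fixed $m-n$. We prove that every nondegenerate entry law of finite variance behaves like the Gaussian one. After normalization, $A$ can be coupled with a Gaussian matrix so that the $\lambda_k$, and also the $\kappa_k$, agree up to a factor $1+o(1)$, simultaneously for all $k\le(1-\eps)n$ and uniformly in $m\ge n$. In particular, the hard edge universality theorem of Tao and Vu needs only two moments, and $\lambda_1/(\sqrt m-\sqrt n)^2\to1$ whenever $m-n\to\infty$. Examples show that no weaker moment condition suffices, that the range of $k$ cannot be enlarged, and that no convergence rate holds in general.
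\end{abstract}

\section{Introduction}
A condition number measures how strongly the solution of a numerical problem reacts to errors in the data. Its typical size is usually assessed by drawing the data at random. Let $\F$ be $\mathbb R$ or $\mathbb C$, let $A\in\F^{m\times n}$, and put $\alpha=m-n\ge0$. We write $\lambda_k=\lambda_k(A)$ for the $k$th smallest eigenvalue of $W=A^*A$, and consider
\[
\kappa_k^2(A)=\frac{\sum_{j=1}^n\lambda_j}{\lambda_k},\qquad k=1,\dots,n.
\]
The quantity $\kappa_1(A)=\kappa_D(A)=\|A\|_F\|A^\dagger\|_2$ is the condition number introduced by Demmel \cite{Demmel}.

For Gaussian matrices much can be computed. Edelman found the laws of $\lambda_1$ and $\kappa_D$ in the square case \cite{Ed88,Ed92}. Dharmawansa, McKay and Chen \cite{DMC} treated complex Gaussian matrices with any fixed $\alpha$. They obtained the limiting densities of $\kappa_1^2/n^3$ and $\kappa_2^2/n^3$, and pointed to general $k$ as a further direction.

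Outside the Gaussian case, the basic result is due to Tao and Vu \cite{TV}. For fixed $\alpha$ and $k$, they showed that $n\lambda_k$ has the same limit law as for Gaussian matrices, provided that the entries are standardized and have a finite moment of sufficiently high order (order $10^4$ suffices). Later work covers sparse matrices \cite{CL} and L\'evy matrices \cite{Lou}, and gives quantitative or uniform versions under strong moment assumptions \cite{Wang,Vianna}. Local Marchenko--Pastur laws at the hard edge were proved in \cite{CMS} and, under a fourth moment and a truncation hypothesis, in \cite{KM}.

When only the variance is assumed finite, less is known. The order of magnitude of $\lambda_1$ was determined in \cite{RT,Tat,DF}. Recently, Fernandez and Polavarapu \cite{FP} determined that of $\lambda_k$ for $k\le(1-\eps)n$, up to constant factors and with exponential tail bounds. The sharp asymptotic $\lambda_1\sim(\sqrt m-\sqrt n)^2$ was proved by Tikhomirov \cite{Tik} when $m/n$ tends to a limit larger than one; see also \cite{CT}. To our knowledge, neither the limit law for fixed $\alpha$ nor the sharp constant for $1\ll\alpha\ll n$ has been obtained under this assumption.

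This paper settles both questions, and treats all $m\ge n$ and all $k\le(1-\eps)n$ together. Let the entries be independent copies of a variable with variance one and arbitrary mean $\mu$. In the complex case, assume that its law is not concentrated on a line. Our main result, Theorem \ref{th:main}, couples $A$ with a standard Gaussian matrix $Z$ over $\F$ so that
\[
\max_{k\le(1-\eps)n}\left|\frac{\lambda_k(A)}{\lambda_k(Z)}-1\right|\to0,
\qquad
\max_{k\le(1-\eps)n}\left|\frac{\kappa_k^2(A)}{(1+|\mu|^2)\kappa_k^2(Z)}-1\right|\to0
\]
in probability, uniformly in $m\ge n$. Theorem \ref{th:sharp} shows that the moment assumption, the range of $k$ and the absence of a rate are all optimal.

For fixed $\alpha$ we follow the sampling and projection scheme of \cite{TV}. What allows us to drop the high moments is a second moment bound for diagonal resolvent entries at the microscopic scale (Lemma \ref{le:diag}). The same bound gives a local law on the negative axis. To exclude eigenvalues below $(\sqrt m-\sqrt n)^2$ we evaluate the resolvent at a random point to the left of the spectrum, an idea from the barrier method \cite{BSS,SV,CT}. We use a single such point and one leave-one-out inequality in place of an iteration, and this works however slowly $\alpha$ grows.

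\section{Preliminaries}
We work with a class of matrices that is slightly wider than the identically distributed one.

\begin{definition}
Fix $\mu\in\F$ and a function $\tau\le1$ with $\tau(K)\to0$ as $K\to\infty$. If $\F=\mathbb C$, fix also $\rho\in\mathbb C$ with $|\rho|<1$. A random matrix or vector is \emph{admissible} if its entries are independent and each has the form $\mu+z$, where
\[
\E z=0,\qquad \E|z|^2=1,\qquad \E[|z|^2;|z|>K]\le\tau(K)\quad(K\ge1),
\]
and, if $\F=\mathbb C$, $\E z^2=\rho$.
\end{definition}

Call a law \emph{nondegenerate} if it is not concentrated on a point ($\F=\mathbb R$) or on a line ($\F=\mathbb C$). Independent copies of any nondegenerate variable of finite variance form an admissible matrix after division by the standard deviation. The standard Gaussian matrix $Z$ has $\mu=\rho=0$.

Limits are taken as $n\to\infty$ along an arbitrary sequence of admissible matrices with the same $\mu,\rho,\tau$, so they are uniform over this class. Throughout, $n$ is large. Constants $c,C>0$ may depend on $\mu,\rho,\tau$, and on $D$ when we assume $m\le Dn$. We write $\one$ for the all-ones vector, and $o_P,O_P$ for orders in probability. Uniform integrability gives
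\begin{equation}\label{eq:lln}
\tr W=(1+|\mu|^2+o_P(1))\,mn .
\end{equation}
It also gives, uniformly over the entries as $\theta\to0$ in $\F$,
\begin{equation}\label{eq:cf}
\E e^{\mathrm i\operatorname{Re}(\bar\theta z)}=1-\tfrac12\sigma(\theta)+o(|\theta|^2),
\end{equation}
where $\sigma(\theta)=\theta^2$ if $\F=\mathbb R$ and $\sigma(\theta)=\frac12(|\theta|^2+\operatorname{Re}(\rho\bar\theta^2))$ if $\F=\mathbb C$.

For a matrix $A$ of any shape and $\eta>0$, put
\[
R=\eta(A^*A+\eta)^{-1},\quad \tilde R=\eta(AA^*+\eta)^{-1},\quad N=\tr R,\quad\tilde N=\tr\tilde R .
\]
Both matrices lie between $0$ and $I$ and increase with $\eta$, while $N/\eta$ decreases. The difference $\tilde N-N$ is the number of rows minus the number of columns. Let $x_i^*$ be the $i$th row, and let the superscript $(i)$ indicate its deletion. The Schur complement formula gives
\begin{equation}\label{eq:schur}
\tilde R_{ii}=\frac{\eta}{\eta+Q_i},\qquad Q_i=x_i^*R^{(i)}x_i .
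\end{equation}
By interlacing, $N\le N^{(i)}\le N+1$, and a rank-one change of $A$ moves $N$ and $\tilde N$ by at most one. The corresponding facts for columns follow by taking adjoints.

Let $E_\pm=(\sqrt m\pm\sqrt n)^2$. The Marchenko--Pastur measure of total mass $n$ is
\[
\nu(dx)=\frac{\sqrt{(E_+-x)(x-E_-)}}{2\pi x}\,dx,\qquad E_-<x<E_+ .
\]
Define its quantiles $\gamma_k$ by $\nu([0,\gamma_k])=k$. The function $N_*(\eta)=\int\eta(x+\eta)^{-1}\nu(dx)$ satisfies \cite{BS}
\begin{equation}\label{eq:mp}
(\alpha+N_*)(\eta+N_*)=m\eta .
\end{equation}
For $m\le Dn$ and $\eta\le n$, this implies
\begin{equation}\label{eq:mp2}
\frac{\eta}{D+1}\le N_*\le\sqrt{n\eta},\qquad
\frac{d\log N_*}{d\log\eta}=\frac{N_*+\alpha}{2N_*+\alpha+\eta}\ge c .
\end{equation}

The next three lemmas are proved in the Appendix. The first is of a standard type; compare \cite{CT}.

\begin{lemma}\label{le:quad}
Let $z$ be a centered admissible vector, let $K\ge1$, and put $t_j=|z_j|^21_{\{|z_j|>K\}}$.

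{\rm(i)} For every deterministic $B$,
\[
z^*Bz-\tr B=\Delta+\sum_jB_{jj}(t_j-\E t_j),\qquad \E|\Delta|^2\le9K^2\|B\|_F^2 .
\]
Hence $\E|z^*Bz-\tr B|\le3K\|B\|_F+2\tau(K)\sum_j|B_{jj}|$. If $\F=\mathbb C$, the last bound also holds for $\E|z^TBz-\rho\tr B|$.

{\rm(ii)} There is a nondecreasing $\omega:[0,1]\to[0,1]$ with $\omega(0+)=0$, depending only on $\tau$, such that for all deterministic $H,v$ and every event $\mathcal E$,
\[
\E[\|v+Hz\|^2;\mathcal E]\ge\bigl(1-\omega(\PP(\mathcal E^c))\bigr)\|H\|_F^2 .
\]
\end{lemma}

\begin{lemma}\label{le:deloc}
Let $A$ be admissible, with both dimensions within $\sqrt n$ of $n$. With probability at least $1-Ce^{-c\sqrt n}$,
\[
\tilde N(\sqrt n)\ge n^{3/4}/4\qquad\text{and}\qquad\max_i\tilde R_{ii}(\sqrt n)\le Cn^{-1/4}.
\]
\end{lemma}

\begin{lemma}\label{le:diag}
There are constants $M_0,C_0\ge1$ with the following property. Let $A$ be admissible, $\eta\ge1/n$ and $M\ge M_0$. Suppose that $M\ge\log^2n$, or that both dimensions of $A$ are within $\sqrt n/2$ of $n$. Then, for all $i$ and $j$,
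\[
\E\bigl[(MR_{jj}/\eta-C_0)_+^2;\ \tilde N\ge M\bigr]\le\frac C{M^2},\qquad
\E\bigl[(M\tilde R_{ii}/\eta-C_0)_+^2;\ N\ge M\bigr]\le\frac C{M^2}.
\]
\end{lemma}

\section{Resolvent trace of $A^*A$}
In this section we show that $N$ is close to $N_*$ on all relevant scales at once. The truncation error $\tau(K)$ cannot be summed over the scales, so the proof is arranged to incur it only once.

\begin{theorem}\label{th:local}
Let $n\le m\le Dn$, and let $L=L_n\to\infty$ with $L\ge\sqrt\alpha$. Put $\mathcal I=\{0<\eta\le n:N_*(\eta)\ge L\}$. Then, in probability,
\begin{equation}\label{eq:local}
\sup_{\eta\in\mathcal I}\left|\frac{N(\eta)}{N_*(\eta)}-1\right|\to0 .
\end{equation}
\end{theorem}

\begin{proof}
By the rank-one bound we may assume $\mu=0$. Fix $0<\delta\le1$, and let $\eta_l=n(1+\delta)^{-l}$, $l\ge0$, run through the points of this form in $\mathcal I$. By (\ref{eq:mp2}),
\begin{equation}\label{eq:sum}
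\sum_lN_*(\eta_l)^{-1/2}\le C_\delta L^{-1/2}.
\end{equation}
Put $C_1=4D$ and $\Omega_l=\{C_1^{-1}\le N(\eta_l)/N_*(\eta_l)\le C_1\}$. We work at $\eta=\eta_l$ and often omit $l$. Lemma \ref{le:diag} will be used with $M\ge cN_*$. Its hypotheses hold because $\eta\ge N_*^2/n$, and because $M<\log^2n$ forces $\alpha\le L^2\le C\log^4n$.

We first compare $Q_i$ with $N$. The event $\Omega_l$ is contained in
\[
\Omega_l^{(i)}=\{N_*/C_1\le N^{(i)}\le C_1N_*+1\},
\]
which is independent of $x_i$. On this event $\tilde N^{(i)}\ge M:=(\alpha+N_*)/(2C_1)$. Moreover $\eta/M\le CN_*/n$, by (\ref{eq:mp}) and (\ref{eq:mp2}). Lemma \ref{le:diag}, applied to $A^{(i)}$, therefore gives
\[
R^{(i)}_{jj}\le\frac{CN_*}{n}(1+\zeta_{ij}),\qquad \E[\zeta_{ij};\Omega_l^{(i)}]\le\frac C{N_*},
\]
with $\zeta_{ij}\ge0$ independent of $x_i$. Apply Lemma \ref{le:quad}(i) to $x_i$ and $R^{(i)}$, writing $\Delta_i$ and $t_{ij}$ for the resulting variables. On $\Omega_l$ we obtain
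\[
e_{il}:=\frac{|Q_i-N|}{N_*}\le\frac{1+|\Delta_i|}{N_*}+C\tau(K)+\frac Cn\sum_jt_{ij}+\frac Cn\sum_j\zeta_{ij}t_{ij}.
\]
The two middle terms do not depend on $l$, and their mean is at most $C\tau(K)$. Since $\|R^{(i)}\|_F^2\le N^{(i)}$, the other two terms have expectation at most $CKN_*^{-1/2}$ on $\Omega_l^{(i)}$. Thus (\ref{eq:sum}) yields
\[
\E\max_l1_{\Omega_l}e_{il}\le C\tau(K)+C_\delta KL^{-1/2}.
\]
As $K$ is arbitrary, the left side tends to zero, uniformly in $i$.

Next, summing (\ref{eq:schur}) over $i$ gives
\begin{equation}\label{eq:sc}
\frac{(\alpha+N)(\eta+N)}{m\eta}-1=\frac1m\sum_{i=1}^m\frac{N-Q_i}{\eta+Q_i}.
\end{equation}
Put $M'=N_*/C_1$ and $\zeta_{il}'=(M'/(\eta+Q_i)-C_0)_+$. Lemma \ref{le:diag} gives $\E[\zeta'_{il};\Omega_l]\le C/N_*$. If $\zeta'_{il}>0$ on $\Omega_l$, then $Q_i<M'\le N$, and so $e_{il}\le C_1$. Consequently, on $\Omega_l$,
\[
\frac{|N-Q_i|}{\eta+Q_i}\le C_1e_{il}(C_0+\zeta'_{il})\le C(e_{il}+\zeta'_{il}).
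\]
Using (\ref{eq:sum}) again, we find that the left side of (\ref{eq:sc}), multiplied by $1_{\Omega_l}$, is $o_P(1)$ uniformly in $l$. For $N\ge N_*/C_1$, the derivative of $\log((\alpha+N)(\eta+N))$ with respect to $\log N$ is at least $N/(\eta+N)\ge c$. Comparison with (\ref{eq:mp}) now shows that
\begin{equation}\label{eq:boot}
\max_l1_{\Omega_l}\left|N(\eta_l)/N_*(\eta_l)-1\right|=o_P(1).
\end{equation}

It remains to remove the indicators. If $\tr W\le2mn$, Jensen's inequality gives $n/(1+2D)\le N(n)\le n$. Hence $\PP(\Omega_0)\to1$. By monotonicity, $N/N_*$ changes by a factor of at most $1+\delta$ as $\eta$ decreases from $\eta_l$ to $\eta_l/(1+\delta)$. So when the maximum in (\ref{eq:boot}) is at most $1/2$, each $\Omega_l$ implies $\Omega_{l+1}$. All $\Omega_l$ therefore hold with probability tending to one, and the supremum in (\ref{eq:local}) is at most $\delta+o_P(1)$. Since $\delta$ is arbitrary, the theorem follows.
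\end{proof}

\section{Asymptotic characterization of $\kappa_k^2(A)$ for large $k+\alpha$}
We now convert Theorem \ref{th:local} into information on individual eigenvalues. Let $m\le Dn$, let $r\to\infty$ with $\alpha\le r\le m$, and put $w=r^2/n$. After passing to a subsequence we may assume
\[
\alpha/r\to a,\qquad 1+\sqrt{m/n}\to b,\qquad E_\pm/w\to e_\pm .
\]
Here $e_-=a^2/b^2$ and $e_-+4D^{-2}\le e_+\le\infty$. The image of $\nu/r$ under $x\mapsto x/w$ has a density that is bounded by $Cx^{-1/2}$ and converges to
\[
f(x)=\frac{b}{2\pi x}\sqrt{(1-x/e_+)(x-e_-)},\qquad e_-<x<e_+ .
\]
The total mass of $f$ is $\lim n/r\in(0,\infty]$.

\begin{lemma}\label{le:count}
In this setting, let $B_n$ be deterministic matrices with $n$ columns whose resolvent traces satisfy (\ref{eq:local}) with $L=o(r)$. If $\varphi$ is almost everywhere continuous on $[0,\infty)$ and $(1+x)\varphi(x)$ is bounded, then
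\[
\frac1r\sum_{j=1}^n\varphi\bigl(\lambda_j(B_n)/w\bigr)\to\int\varphi f\,dx .
\]
\end{lemma}

\begin{proof}
Let $0<t\le t_0=D^{-2}$. By dominated convergence, $N_*(tw)/r$ tends to $\int t(x+t)^{-1}f\,dx>0$. Hence $tw\in\mathcal I$ for large $n$, and the claim holds for $\varphi(x)=(x+t)^{-1}$.

The measures $(x+t_0)^{-1}r^{-1}\sum_j\delta_{\lambda_j(B_n)/w}$ thus have bounded mass. Any weak limit point $\pi$ on $[0,\infty]$ satisfies
\[
\int\frac{x+t_0}{x+t}\,\pi(dx)=\int\frac{f(x)}{x+t}\,dx
\]
for $t\le t_0$, and then for all $t>0$ by analyticity. Letting $t\to\infty$ gives $\pi(\{\infty\})=0$. By uniqueness of Stieltjes transforms, $\pi=(x+t_0)^{-1}f\,dx$, which proves the lemma.
\end{proof}

This lemma does not rule out $o(\alpha)$ eigenvalues far below $E_-$. The next theorem does.

\begin{theorem}\label{th:edge}
If $A$ is admissible and $m-n\to\infty$, then $\lambda_1/(\sqrt m-\sqrt n)^2\to1$ in probability.
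\end{theorem}

\begin{proof}
Suppose first that $m\le Dn$. Direct integration gives
\begin{equation}\label{eq:Phi}
\Phi:=\int\frac{\nu(dx)}{x-E_-}=\frac{\sqrt n}{\sqrt m-\sqrt n},\qquad\frac m{(1+\Phi)^2}=E_- .
\end{equation}
Fix $\Lambda>1$ and put $\Theta=\Lambda\Phi/E_-$. We have $\Phi\ge c$ and $\Phi E_-\ge c\alpha$, so $\sqrt\Theta=o(\Phi)$. For a matrix $B$ with $n$ columns, define $u(B)<\lambda_1(B)$ and $\phi(B)$ by
\[
\tr(B^*B-u(B))^{-2}=\Theta,\qquad\phi(B)=\tr(B^*B-u(B))^{-1}.
\]
We claim that
\begin{equation}\label{eq:claim}
\lambda_1\le(1+o_P(1))E_-,\qquad\max_{B\in\{A,A^{(1)},\dots,A^{(m)}\}}\phi(B)\le(1+o_P(1))\Phi .
\end{equation}

Take $r=\alpha$ and $L=\sqrt\alpha$, so that $e_->0$. It suffices to prove (\ref{eq:claim}) along subsequences on which the above limits exist and (\ref{eq:local}) holds almost surely. Since $0\le N^{(i)}-N\le1$, Lemma \ref{le:count} then applies pathwise to every sequence of matrices $B$ chosen from the set in (\ref{eq:claim}). It gives $\limsup\lambda_1(B)/w\le e_-$, which proves the first assertion. In particular $u(B)\le(e_-+\delta)w$ eventually, for each fixed $\delta>0$.

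At most $(C\delta^{3/2}+o(1))r$ eigenvalues lie below $(e_-+2\delta)w$. Since $\Theta\le C\Lambda r/w^2$, the Cauchy--Schwarz inequality bounds their contribution to $\phi(B)$ by $(C\sqrt\Lambda\,\delta^{3/4}+o(1))r/w$. The other eigenvalues contribute at most
\[
\frac rw\left(\int_{x>e_-+2\delta}\frac{f(x)}{x-e_--\delta}\,dx+o(1)\right).
\]
By dominated convergence, this integral tends to $\int f(x)(x-e_-)^{-1}dx=\lim w\Phi/r>0$ as $\delta\to0$. This proves (\ref{eq:claim}).

Write $u=u(A)$, $u_i=u(A^{(i)})$ and $H_i=(W^{(i)}-u_i)^{-1}$. The matrix $H_i$ is positive definite and independent of $x_i$, and $\|H_i\|_F^2=\Theta$. Since $W^{(i)}\le W$, we have $u_i\le u$. The Sherman--Morrison formula now gives the key inequality
\begin{equation}\label{eq:key}
\phi(A)+u\Theta=\sum_ix_i^*(W-u)^{-2}x_i\ge\sum_ix_i^*(W-u_i)^{-2}x_i=\sum_i\frac{\|H_ix_i\|^2}{(1+x_i^*H_ix_i)^2}.
\end{equation}

To bound the denominators, write $x_i=\bar\mu\one+z_i$. By Lemma \ref{le:quad}(i), (\ref{eq:claim}) and $\sqrt\Theta=o(\Phi)$, we have $z_i^*H_iz_i\le(1+o_P(1))\Phi$. Next, $\bar\mu\one=x_{\rm av}-z_{\rm av}$, where the averages are over the indices other than $i$. From $x_{\rm av}x_{\rm av}^*\le W^{(i)}/(m-1)$ we get
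\[
x_{\rm av}^*H_ix_{\rm av}\le\frac{1+(u_i)_+\sqrt\Theta}{m-1},\qquad z_{\rm av}^*H_iz_{\rm av}\le\sqrt\Theta\,\|z_{\rm av}\|^2 .
\]
Both are $o_P(\Phi)$, because $u_i\le\lambda_1=O_P(m)$ and $\E\|z_{\rm av}\|^2\le2$. Hence $x_i^*H_ix_i\le(1+o_P(1))\Phi$, with an error bound uniform in $i$.

For fixed $\delta>0$, let
\[
\mathcal E=\{\lambda_1\le(1+\delta)E_-,\ \phi(A)\le2\Phi\},\qquad\mathcal E_i=\mathcal E\cap\{x_i^*H_ix_i\le(1+\delta)\Phi\}.
\]
Then $\max_i\PP(\mathcal E_i^c)\to0$. Lemma \ref{le:quad}(ii), applied conditionally on $A^{(i)}$, gives $\E[\|H_ix_i\|^2;\mathcal E_i]\ge(1-o(1))\Theta$. Multiply (\ref{eq:key}) by $1_{\mathcal E}/\Theta$, take expectations, and use $u<\lambda_1$ and (\ref{eq:Phi}):
\[
\frac{2E_-}{\Lambda}+\E[\lambda_1;\mathcal E]\ge\frac{(1-o(1))\,m}{(1+\delta)^2(1+\Phi)^2}=\frac{(1-o(1))E_-}{(1+\delta)^2}.
\]
So the nonnegative variable $(1+\delta-\lambda_1/E_-)1_{\mathcal E}$ has mean at most $3\delta+2/\Lambda+o(1)$. As $\delta$ and $\Lambda$ are arbitrary, $\lambda_1/E_-\to1$ in probability.

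By passing to subsequences, it remains to treat $m/n\to\infty$, where $E_-/m\to1$. Fix an integer $D\ge2$ and split the rows into blocks $A_h$ with $m_h\in[Dn,2Dn]$ rows each. Since $\lambda_1\ge\sum_h\lambda_1(A_h)$, the case already proved gives
\[
\E\min(\lambda_1/m,1)\ge\sum_h\frac{m_h}m\,\E\min(\lambda_1(A_h)/m_h,1)\ge(1-D^{-1/2})^2-o(1).
\]
Thus $\lambda_1\ge(1-o_P(1))m$. The reverse bound follows from the law of large numbers for $\|Av\|^2$ with $v=(1,-1,0,\dots,0)^T/\sqrt2$.
\end{proof}

\begin{theorem}\label{th:rigid}
Let $A$ be admissible with $m\ge n$, let $\eps>0$, and let $\ell_n\to\infty$. Then, in probability,
\[
\max\bigl\{|\lambda_k/\gamma_k-1|:\ k\le(1-\eps)n,\ k+\alpha\ge\ell_n\bigr\}\to0 .
\]
\end{theorem}

\begin{proof}
Suppose that $m\le Dn$, and take $L=\sqrt{\alpha+\ell_n}$. Pass to a subsequence on which (\ref{eq:local}) holds almost surely, and on which either $\alpha$ is constant or $\lambda_1/E_-\to1$ almost surely. Fix a sample point and any indices $k=k_n$ in the stated range. We apply Lemma \ref{le:count} with $r=k+\alpha$, along a further subsequence. It shows that the counting functions of the points $\lambda_j/w$, divided by $r$, converge to the distribution function of $f$. Also $k/r\to1-a$.

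If $a<1$, then $0<1-a<\int f$, because $k\le(1-\eps)n$. Since $f>0$ on $(e_-,e_+)$, both $\lambda_k/w$ and $\gamma_k/w$ converge to the same positive quantile of $f$. If $a=1$, then $\gamma_k/w\to e_->0$ and $\limsup\lambda_k/w\le e_-$. In this case $\alpha\to\infty$, and $\lambda_k\ge\lambda_1\sim E_-$ gives the matching lower bound.

Now suppose that $m/n\to\infty$. Then $\gamma_k/m\to1$ uniformly in $k$, and Theorem \ref{th:edge} supplies the lower bound. For the centered matrix $A^0=A-\E A$, that theorem and (\ref{eq:lln}) give
\[
\sum_j\bigl(\lambda_j(A^0)-\lambda_1(A^0)\bigr)=o_P(mn).
\]
Hence $\lambda_k\le\lambda_{k+1}(A^0)\le(1+o_P(1))m$, uniformly for $k\le(1-\eps)n$.
\end{proof}

The proof also shows that $\gamma_k\asymp(k+\alpha)^2/n$ in the stated range when $m\le Dn$, and that $\gamma_k\sim E_-$ when $k$ is fixed and $\alpha\to\infty$. With (\ref{eq:lln}) we obtain the following.

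\begin{corollary}
In the range of Theorem \ref{th:rigid}, $\kappa_k^2(A)=(1+|\mu|^2+o_P(1))\,mn/\gamma_k$ uniformly in $k$. In particular, whenever $m-n\to\infty$,
\[
\kappa_D^2(A)=\bigl(1+|\mu|^2+o_P(1)\bigr)\frac{mn}{(\sqrt m-\sqrt n)^2}.
\]
\end{corollary}

\section{Asymptotic characterization of $\kappa_k^2(A)$ for fixed $k$ and $\alpha$}
When $k$ and $\alpha$ are fixed, $\lambda_k$ fluctuates on its own scale. To identify its law we need a central limit theorem for the projection of a column onto the orthogonal complement of most of the others. The following lemma provides the hypotheses. Its last two assertions serve only to remove the effects of $\mu$ and $\rho$.

\begin{lemma}\label{le:null}
Let $\alpha$ be fixed, and let $A$ be admissible with entries having densities on $\F$. Let $P_d$ be the orthogonal projection, of rank $d$, onto the orthogonal complement of the first $m-d$ columns. For each fixed $d>\alpha$, in probability,
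\[
\max_i(P_d)_{ii}\to0,\qquad S_d:=\|\mu P_d\one\|^2\to0,
\]
and, if $\F=\mathbb C$, $T_d:=\tr(P_d\overline{P_d})\to0$.
\end{lemma}

\begin{proof}
The projection $P_d$ is bounded above by the matrix $\tilde R(\sqrt n)$ of the first $m-d$ columns. So the first assertion follows from Lemma \ref{le:deloc}.

Both $S_d$ and $T_d$ are nondecreasing in $d$, so it suffices to prove that they vanish for some $d\to\infty$. Put $d_0=\lfloor m/2\rfloor$, $d_1=\lceil\sqrt n\,\rceil$ and $d_2=\lceil\log n\rceil$. Write $P=P_d$ and $v=\mu P\one$, and let $y=\mu\one+z$ be the next column. Then
\[
P_{d-1}=P-\frac{Pyy^*P}{\|Py\|^2}.
\]
Let $\E_d$ denote expectation conditional on the first $m-d$ columns.

Since $P_{d_0}$ annihilates the average of the first $m-d_0$ columns, $\E S_{d_0}\le2$. On the event $\mathcal A=\{S_{d_0}\le\log n\}$ and for $d_1<d\le d_0$, Lemma \ref{le:quad}(i) shows that $\|Py\|^2\le2d$ with conditional probability $1-o(1)$, uniformly. Moreover,
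\[
S_{d-1}=S_d-\frac{|S_d+v^*z|^2}{\|Py\|^2}.
\]
Lemma \ref{le:quad}(ii) with $H=v^*$ gives $\E_dS_{d-1}\le(1-\frac1{3d})S_d$ on $\mathcal A$. Therefore $\E[S_{d_1};\mathcal A]\le C(d_1/d_0)^{1/3}\to0$, while $\PP(\mathcal A)\to1$.

Now let $\F=\mathbb C$, and put $\Gamma=\overline PP=P^TP$. This matrix is symmetric and has rank at most $d$. It satisfies
\[
\tr\Gamma=\|\Gamma\|_F^2=T_d\le d,\qquad\sum_i|\Gamma_{ii}|\le\sqrt{dT_d}.
\]
Expanding the trace gives
\[
T_d-T_{d-1}=\frac{2\|\Gamma y\|^2}{\|Py\|^2}-\frac{|y^T\Gamma y|^2}{\|Py\|^4}\ \ge0 .
\]
We work on $\{S_{d_1}\le1\}$ with $d_2<d\le d_1$. In the expansion
\[
y^T\Gamma y=v^T\Gamma v+2v^T\Gamma z+z^T\Gamma z,
\]
the first two terms have total conditional $L^1$ norm at most $3\sqrt{T_d}$. By Lemma \ref{le:quad}(i), it follows that $\E_d|y^T\Gamma y-\rho T_d|\le o(1)\sqrt{dT_d}$. Hence, for fixed $\delta>0$, the inequalities
\[
|y^T\Gamma y|^2\le(|\rho|^2+\delta)\,dT_d,\qquad\bigl|\|Py\|^2-d\bigr|\le\delta d
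\]
hold with conditional probability $1-o(1)$, uniformly. Restricting to this event and using Lemma \ref{le:quad}(ii) with $H=\Gamma$, we obtain
\[
\E_d(T_d-T_{d-1})\ge\left(\frac{2-o(1)}{1+\delta}-\frac{|\rho|^2+\delta}{(1-\delta)^2}\right)\frac{T_d}d\ge\frac{(1+c)T_d}{d}
\]
for small $\delta$, since $|\rho|<1$. Thus $\E[T_{d_2};S_{d_1}\le1]\le Cd_1(d_2/d_1)^{1+c}\to0$.
\end{proof}

\begin{theorem}\label{th:hard}
Fix $\alpha\ge0$ and $J\ge1$. For admissible $A$, the vector
\[
X_n=\bigl((n\lambda_1)^{-1},\dots,(n\lambda_J)^{-1}\bigr)
\]
converges in distribution to a vector $\Xi\in(0,\infty)^J$ whose law depends only on $\F$, $\alpha$ and $J$.
\end{theorem}

\begin{proof}
Replace each centered entry $z$ by $(1-n^{-20})^{1/2}z+n^{-10}g$, where $g$ is an independent centered Gaussian with the same covariance as $z$. This preserves admissibility, with a larger $\tau$, and moves the singular values by $O_P(n^{-9})$. We may therefore assume that the entries have densities, so that $G=W^{-1}$ exists.

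For every $\ell_n\to\infty$ with $\ell_n\le n/2$, Theorem \ref{th:rigid} gives $n\lambda_{\ell_n}\le C\ell_n^2$ with probability tending to one. It follows that $n\lambda_k$ is tight for each fixed $k$.

We next show that
\[
Y_n=(1+X_{n,1})^{-2}\,\frac1n\sum_jG_{jj}^2
\]
is tight. Take $\theta\ge1$ and $\eta=\theta/n$. The spectral theorem gives $G\le(1+\theta X_{n,1})R/\eta$, so
\[
Y_n\le\frac{\theta^2}n\sum_j(R_{jj}/\eta)^2 .
\]
By Lemma \ref{le:diag} with $M=M_0$, we get $\E[Y_n;\tilde N\ge M_0]\le C\theta^2$. The event $\{\tilde N\ge M_0\}$ contains $\{n\lambda_{\lceil2M_0\rceil}\le\theta\}$, whose probability is close to one for large $\theta$. This proves the tightness of $Y_n$.

We now sample as in \cite{TV}. Fix $s\ge J$, and let $j_1,\dots,j_s$ be independent uniform indices, independent of $A$. Let $g_j$ be the $j$th column of $G^{1/2}$, and put $\hat G=s^{-1}\sum_lg_{j_l}g_{j_l}^*$. Given $A$, the mean of $\hat G$ is $G/n$, and
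\[
\E\bigl[\|\hat G-G/n\|_F^2\bigm|A\bigr]\le\frac1{sn}\sum_jG_{jj}^2=\frac{(1+X_{n,1})^2Y_n}{s}.
\]
Let $\hat X_{n,s}$ list the $J$ largest eigenvalues of $\hat G$ in decreasing order. By the inequalities of Weyl and Chebyshev, for every $\delta>0$,
\begin{equation}\label{eq:sample}
\lim_{s\to\infty}\limsup_{n\to\infty}\PP\bigl(\|\hat X_{n,s}-X_n\|_\infty>\delta(1+X_{n,1})\bigr)=0 .
\end{equation}

With probability tending to one, the sampled indices are distinct and form a set $\mathcal S$. Condition on $\mathcal S$ and on the columns outside it. Let $U$ be an $m\times(s+\alpha)$ matrix, determined by these columns, whose columns are an orthonormal basis of their orthogonal complement. The nonzero eigenvalues of $s\hat G$ are those of the principal submatrix
\[
G_{\mathcal S\mathcal S}=(A_{\mathcal S}^*UU^*A_{\mathcal S})^{-1},
\]
where $A_{\mathcal S}$ consists of the sampled columns. For fixed $\vartheta\in\F^{s+\alpha}$, put $h=U\vartheta$, so that $\|h\|=\|\vartheta\|$. Lemma \ref{le:null} shows that $\max_i|h_i|$ and $\mu h^*\one$ tend to zero in probability, as does $h^Th$ in the complex case. By (\ref{eq:cf}), the conditional characteristic function of each column of $U^*A_{\mathcal S}$ converges to that of a standard Gaussian vector over $\F$. These columns are conditionally independent. Hence $U^*A_{\mathcal S}$ converges in distribution to a standard Gaussian $(s+\alpha)\times s$ matrix $Z_s$, and
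\[
\hat X_{n,s}\ \Rightarrow\ \Xi_s:=\bigl((s\lambda_k(Z_s))^{-1}\bigr)_{k\le J}.
\]

Taking $\delta=1/2$ in (\ref{eq:sample}), we have $X_{n,1}\le1+2\|\hat X_{n,s}\|_\infty$ outside an event of arbitrarily small probability, for a suitable fixed $s$. Thus $X_n$ is tight. Now (\ref{eq:sample}) gives
\[
\lim_{s\to\infty}\limsup_{n\to\infty}d_P(X_n,\Xi_s)=0,
\]
where $d_P$ is the Prokhorov distance between laws. So $(\Xi_s)$ is a Cauchy sequence for $d_P$, and $X_n$ converges to its limit $\Xi$. This limit involves only Gaussian matrices. Its coordinates are positive because $n\lambda_J$ is tight.
\end{proof}

Combining this with (\ref{eq:lln}) extends the limit theorems of \cite{Ed92,DMC} to all nondegenerate laws of finite variance.

\begin{corollary}\label{co:hard}
For admissible $A$ and fixed $\alpha$ and $J$,
\[
\frac{\bigl(\kappa_1^2(A),\dots,\kappa_J^2(A)\bigr)}{(1+|\mu|^2)\,n^3}\ \Rightarrow\ \Xi .
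\]
\end{corollary}

\begin{rem}
Since $\Xi$ is also the Gaussian limit, the known formulas apply to it. For $\F=\mathbb C$, the densities of its first two coordinates are given in \cite[Theorems 4.1 and 6.1]{DMC}. Its first coordinate has distribution function $e^{-1/v}\det[I_{j-l}(2/\sqrt v)]_{j,l=1}^\alpha$, where $I_j$ is the modified Bessel function \cite{FH}. For $\F=\mathbb R$ and $\alpha=0$, we obtain Edelman's law \cite{Ed88},
\[
\PP(n\lambda_1>t)\to e^{-t/2-\sqrt t},
\]
for every entry distribution of variance one.
\end{rem}

\section{Asymptotic characterization of $\kappa_k^2(A)$ for arbitrary dimensions}
The two regimes combine to give the main result.

\begin{theorem}\label{th:main}
For every $\eps>0$ there is $n_0=n_0(\eps,\mu,\rho,\tau)$ with the following property. If $m\ge n\ge n_0$, then every admissible $A\in\F^{m\times n}$ can be coupled with a standard Gaussian $Z\in\F^{m\times n}$ so that, with probability at least $1-\eps$,
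\[
\left|\frac{\lambda_k(A)}{\lambda_k(Z)}-1\right|\le\eps
\quad\text{and}\quad
\left|\frac{\kappa_k^2(A)}{(1+|\mu|^2)\kappa_k^2(Z)}-1\right|\le\eps
\qquad\text{for all }k\le(1-\eps)n .
\]
\end{theorem}

\begin{proof}
By (\ref{eq:lln}) it suffices to prove the first inequality for every $\eps$. Suppose that it fails along a sequence with $n\to\infty$. We may assume that $\alpha$ is constant or tends to infinity. If $\alpha\to\infty$, Theorem \ref{th:rigid} applies to all $k\le(1-\eps)n$ for both matrices, and any coupling works.

Let $\alpha$ be constant. Since Theorem \ref{th:rigid} holds for every $\ell_n\to\infty$, a diagonal argument provides a fixed $J$ with the following property. For large $n$ and under any coupling, the inequality holds for all $J<k\le(1-\eps)n$ with probability at least $1-\eps/2$.

By Theorem \ref{th:hard}, the vectors $(\log(n\lambda_k))_{k\le J}$ of the two matrices have the same limit law. By Strassen's theorem they can be coupled so that their difference tends to zero in probability. Sampling each matrix from its conditional law given its vector extends this to a coupling of $A$ and $Z$. The inequality then holds for all $k\le(1-\eps)n$ with probability at least $1-\eps$, a contradiction.
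\end{proof}

We finish by showing that three features of Theorem \ref{th:main} cannot be improved.

\begin{theorem}\label{th:sharp}
In each case below there are a symmetric nondegenerate variable $\xi\in\F$ and a subsequence of $n$ along which the matrix $A$ of independent copies of $\xi$ behaves as stated.

{\rm(a)} Given a fixed $\alpha$ and a function $0\le h(x)=o(x^2)$ as $x\to\infty$, we have $\E h(|\xi|)<\infty$ and $\kappa_D^2(A)/n^3\to\infty$ in probability.

{\rm(b)} Given $m=m(n)$ with $m-n\to\infty$, and $\eps_n\downarrow0$, we have $\E|\xi|^2<\infty$ and, for some numbers $t_n$,
\[
\PP\bigl(\kappa_D^2(Z)\le t_n\bigr)\to1,\qquad\PP\bigl(\kappa_D^2(A)\ge(1+\eps_n)t_n\bigr)\to1 .
\]

{\rm(c)} Given $m=n$ and integers $0\le r_n=o(n)$, we have $\E|\xi|^2<\infty$ and $\lambda_{n-r_n}(A)/n\to\infty$ in probability.
\end{theorem}

\begin{proof}
Let $\xi$ have an independent uniform sign or phase, and let $\PP(|\xi|=b_l)$ be proportional to $p_l$ for $l\ge0$. Here $p_0=b_0=1$, and for $l\ge1$,
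\[
p_l=\frac{s_l}{m_ln_l},\qquad b_l^2=\frac{d_l}{p_l},\qquad s_l\ge l,
\]
where $m_l=m(n_l)$. The parameters are chosen inductively, with $n_l$ so large that $p_l\le p_{l-1}/2$ and $b_l\ge2b_{l-1}$. Let $\xi_l$ be $\xi$ conditioned on $|\xi|<b_l$, and let $v_l$ be its variance. This law is bounded and is determined before step $l$.

Take $n=n_l$. With probability $1-O(1/l)$, the number of entries of modulus at least $b_l$ lies in $[s_l/4,4s_l]$. Resampling these entries from the law of $\xi_l$ produces a matrix $A'$ of independent copies of $\xi_l$. On this event,
\begin{equation}\label{eq:lac}
\lambda_1(A)\le\lambda_{4s_l+1}(A'),\qquad\|A\|_F^2\ge\|A'\|_F^2+\tfrac3{16}d_l\,mn .
\end{equation}

For (a), take $s_l=l$. By Theorem \ref{th:hard} there is $C_l$ with $\PP(n\lambda_{4l+1}(A')>C_l)\le1/l$ for all large $n$. Put $d_l=lC_l$, and choose $n_l$ so large that also $p_lh(b_l)=d_lh(b_l)/b_l^2\le2^{-l}$. Then $\E h(|\xi|)<\infty$, and (\ref{eq:lac}) gives $\kappa_D^2(A)\ge\frac3{16}ln^3$ with probability $1-O(1/l)$.

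For (b), take $s_l=l$ and $d_l=2^{-l}$, so that $\E|\xi|^2<\infty$ and $v_l\le2$. For fixed $l$, Theorem \ref{th:rigid} and (\ref{eq:lln}) give $\lambda_{4l+1}(A')\sim v_lE_-$ and $\|A'\|_F^2\sim v_lmn$ in probability. For large $n_l$, (\ref{eq:lac}) therefore yields
\[
\kappa_D^2(A)\ge(1+d_l/16)\,mn/E_-
\]
with probability $1-O(1/l)$. Enlarging $n_l$, we also have $\eps_{n_l}\le d_l/64$ and $\kappa_D^2(Z)\le t_n:=(1+d_l/64)mn/E_-$ with probability at least $1-1/l$.

For (c), take $d_l=2^{-l}$ and $s_l=8(r_{n_l}+l)$. The expected number of resampled entries that share a row or column with another one is $O(s_l^2/n_l)$, which is at most $s_l/l$ for large $n_l$. So with probability $1-O(1/l)$, more than $r_{n_l}$ of them share neither. Then $A-A'$ has more than $r_{n_l}$ singular values of size at least $b_l/2$. For fixed $l$ and $n_l\to\infty$, we have $b_l^2/n_l\to\infty$, while $\|A'\|_2=O_P(\sqrt{n_l})$ because $\xi_l$ is bounded and centered. By Weyl's inequality, a large enough $n_l$ gives $\lambda_{n-r_n}(A)\ge ln$ with probability $1-O(1/l)$.
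\end{proof}

\begin{rem}
Part (b) shows that as soon as $\alpha\to\infty$, finite variance does not force the Kolmogorov distance between the laws of $\kappa_D(A)$ and $\kappa_D(Z)$ to vanish. The multiplicative comparison in Theorem \ref{th:main} is therefore the appropriate one. We do not study the finer fluctuations of $\lambda_1$ for growing $\alpha$; for proportional dimensions these depend on the tail of the entries \cite{BLX}. Our limits hold in probability or in distribution, whereas the limit in \cite{Tik} is almost sure. Finally, a complex law on a line through the origin reduces to the real case, but laws on other lines are not covered.
\end{rem}

\appendix
\section{Some Results on Quadratic Forms}
This appendix proves Lemmas \ref{le:quad}--\ref{le:diag}.

\medskip
{\em Proof of Lemma \ref{le:quad}.}
The variable $\Delta$ is the sum of $\sum_{j\ne l}\bar z_jB_{jl}z_l$ and the centered version of $\sum_jB_{jj}|z_j|^21_{\{|z_j|\le K\}}$. Their $L^2$ norms are at most $\sqrt2\|B\|_F$ and $K\|B\|_F$. The same splitting applies to $z^TBz$. This proves (i).

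For (ii), normalize $\|H\|_F=1$ and put $\delta=\PP(\mathcal E^c)$. Part (i) with $B=H^*H$ gives
\[
\E[\|Hz\|^2;\mathcal E^c]\le\omega_0(\delta):=\inf_{K\ge1}\bigl(\delta+3K\sqrt\delta+\tau(K)\bigr),
\]
and $\omega_0(0+)=0$. If $\delta\le1/2$, then
\[
\E[\|v+Hz\|^2;\mathcal E]\ge\|v\|^2+1-2\delta\|v\|^2-2\omega_0(\delta)\ge1-2\omega_0(\delta).
\]
Take $\omega=\min(1,2\omega_0)$, which equals one for $\delta>1/2$. \hfill$\square$

\medskip
The remaining proofs use a small ball estimate. Bounds like part (i) below are known; see \cite{FP} for the real case. Writing the Laplace transform of a quadratic form as a Gaussian average is a familiar device for heavy-tailed matrices \cite{BG}.

\begin{lemma}\label{le:ball}
Let $x\in\F^d$ be admissible, and let $0\le B\le I$ be deterministic.

{\rm(i)} $\PP(x^*Bx\le c\tr B)\le Ce^{-c\tr B}$.

{\rm(ii)} If $\max_jB_{jj}\le\delta$, then for all $t>0$,
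\[
\E e^{-tx^*Bx}\le(1+ct)^{-(\tr B)/2}+2d\,e^{-c/(t\delta)}.
\]
\end{lemma}

\begin{proof}
Let $\psi_j(\theta)=\E e^{\mathrm i\operatorname{Re}(\bar\theta x_j)}$. By (\ref{eq:cf}) there are $c_0,\theta_0>0$ such that $|\psi_j(\theta)|\le e^{-c_0|\theta|^2}$ for $|\theta|\le\theta_0$. Let $g\in\F^d$ have independent $N(0,1)$ real coordinates, and put $h=B^{1/2}g$. Averaging $\exp(\mathrm i\sqrt{2t}\operatorname{Re}h^*x)$ over $g$ and $x$ in the two possible orders gives
\begin{equation}\label{eq:lap}
\E e^{-tx^*Bx}\le\E\prod_j\bigl|\psi_j(\sqrt{2t}\,h_j)\bigr| .
\end{equation}

In case (ii), all $|\sqrt{2t}\,h_j|$ are at most $\theta_0$ outside an event of probability at most $2d\,e^{-c/(t\delta)}$. The remaining contribution to (\ref{eq:lap}) is at most
\[
\E e^{-2c_0t\,g^*Bg}\le\det(I+4c_0tB)^{-1/2}\le(1+4c_0t)^{-(\tr B)/2}.
\]
The last step uses $1+sy\ge(1+s)^y$ for $s\ge0$ and $0\le y\le1$.

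For (i), take $\sqrt{2t}=\theta_0/2$, and put
\[
\chi(y)=\min(y,(2-y)_+),\qquad F=\Bigl(\sum_j\chi(|h_j|)^2\Bigr)^{1/2}.
\]
The product in (\ref{eq:lap}) is at most $e^{-cF^2}$. The function $F$ is $1$-Lipschitz in $g$, and $\E F^2\ge c\tr B$ because $B_{jj}\le1$. Gaussian concentration gives $\E e^{-cF^2}\le Ce^{-c'\tr B}$ for some $c'>0$. Markov's inequality completes the proof.
\end{proof}

\medskip
{\em Proof of Lemma \ref{le:deloc}.}
Let $\eta=\sqrt n$, let $m'$ be the number of rows, and note that $|N-\tilde N|\le2\sqrt n$. If $\mu=0$, then $\E Q_i=\E N^{(i)}\le\E N+1$. So (\ref{eq:schur}) and Jensen's inequality give
\[
\E\tilde N\ge\frac{m'\eta}{\eta+1+\E N},
\]
whence $\E\tilde N\ge(1-o(1))n^{3/4}$. By the rank-one bound, the latter holds for every $\mu$.

Replacing one row changes $\tilde N$ by at most one, so the bounded differences inequality gives $\PP(\tilde N<n^{3/4}/4)\le e^{-c\sqrt n}$. Outside this event, $N^{(i)}\ge n^{3/4}/5$ for all $i$. Lemma \ref{le:ball}(i), applied conditionally on $A^{(i)}$, gives
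\[
\PP\bigl(Q_i\le cn^{3/4},\ N^{(i)}\ge n^{3/4}/5\bigr)\le Ce^{-cn^{3/4}}.
\]
A union bound and (\ref{eq:schur}) finish the proof. \hfill$\square$

\medskip
{\em Proof of Lemma \ref{le:diag}.}
By taking adjoints, it suffices to prove the first bound. Let $y$ be the $j$th column, and let $\tilde R'$ be the matrix $\tilde R$ formed after deleting it. Put $Y=y^*\tilde R'y$. Then
\[
\frac{MR_{jj}}\eta=\frac M{\eta+Y}\le\min\Bigl(\frac MY,\,Mn\Bigr).
\]
The event $\{\tilde N\ge M\}$ is contained in $\mathcal F=\{\tr\tilde R'\ge M\}$, which is independent of $y$.

Suppose that $M\ge\log^2n$. If $C_0$ is large, Lemma \ref{le:ball}(i) bounds the expectation by $CM^2n^2e^{-cM}$. This is at most $C/M^2$, since $n\le e^{\sqrt M}$.

Suppose now that $M<\log^2n$, and put $B=\tilde R'(\min(\eta,\sqrt n))\le\tilde R'(\eta)$. Apply Lemma \ref{le:deloc} to the matrix without its $j$th column. On $\mathcal F$, outside an event of probability $Ce^{-c\sqrt n}$ that does not depend on $y$, we have $\tr B\ge M$ and $\max_iB_{ii}\le Cn^{-1/4}$. Lemma \ref{le:ball}(ii) and Markov's inequality then give, for $1\le t\le n^{1/8}$,
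\begin{align*}
\PP(Y\le M/t,\ \mathcal F)&\le e^M\Bigl((ct)^{-M/2}+4n\,e^{-cn^{1/8}}\Bigr)+Ce^{-c\sqrt n}\\
&\le(C_2/t)^{M/2}+Cn^{-10},
\end{align*}
for some constant $C_2$. Take $M_0=320$. By monotonicity in $t$, the same probability is at most $Cn^{-10}$ for all $t>n^{1/8}$. With $C_0\ge eC_2$, the expectation is therefore at most
\[
\int_{C_0}^{Mn}2t\bigl((C_2/t)^{M/2}+Cn^{-10}\bigr)\,dt\le Ce^{-M/2}+CM^2n^{-8}\le\frac C{M^2}. \qquad\square
\]

\end{document}
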